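# Large gaps in the Sine$_\beta$ process: the constant for every $\beta$ and any number of intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the asymptotics, including the multiplicative constant, of the probability that the Sine$_\beta$ process has no points in a union of $m$ large intervals, for every $\beta>0$ and every $m$. For $m=1$ this solves a problem of Valkó and Virág and proves a conjecture of Forrester. For $\beta=2$ it completes the Deift–Its–Zhou formula, whose constant was known only for $m\le2$. We prove the same result for the Hua–Pickrell $\beta$-processes, which include the confluent hypergeometric process.

## 1. Introduction

Normalize Sine$_\beta$ to have intensity $1/\pi$. Let $\Sigma=\bigcup_{j=1}^m(a_j,b_j)$ with $a_1<b_1<\dots<b_m$, and let $\mathbb P_\beta(s\Sigma)$ be the probability that $s\Sigma$ contains no point. Throughout,
$$\gamma=\frac\beta2,\qquad \kappa=\frac{\gamma-1}{2\gamma},\qquad \sigma=\gamma\kappa^2 .$$

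### Previous results

* **One gap, $\beta=1,2,4$.** The constant was predicted by Dyson [Dy] and proved by Krasovsky [Kr], Ehrhardt [Eh], and Deift, Its, Krasovsky and Zhou [DIKZ].
* **One gap, all $\beta$.** Valkó and Virág [VV] proved the asymptotics up to an undetermined constant and posed its evaluation as an open problem. Forrester [Fo, §3.1] conjectured its value.
* **Several gaps, $\beta=2$.** After work of Widom [Wi], Deift, Its and Zhou [DIZ] found the theta-function oscillations. Their coefficient of $\log s$ is an unevaluated time average. The existence of a constant term required a Diophantine condition, and its value was not found. Fahs and Krasovsky [FK] found the coefficient and the constant for $m=2$.
* **Confluent hypergeometric kernel.** One symmetric gap was treated in [DKV]. Xu, Zhang and Zhao [XZZ] extended [DIZ] to this kernel. They left open the constant, and for $m\ge3$ the value of the coefficient of $\log s$.

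I know of no earlier result of this precision for several gaps and general $\beta$.

### Results

Let $\gamma_E$ be Euler's constant and $\zeta_{\rm R}$ the Riemann zeta function. Put
$$\varrho(x)=\log\Gamma(1+x)-(x+\tfrac12)\log x+x-\tfrac12\log2\pi-\tfrac1{12x}=O(x^{-3}),$$
$$\mathsf K=\gamma\big(\tfrac1{12}-\zeta_{\rm R}'(-1)\big)+\frac{\gamma_E}{12\gamma}+\sum_{j\ge1}\varrho(j\gamma),$$
$$c_\beta=3\mathsf K-\tfrac34\log2\pi-\tfrac32\log\gamma+\big(\tfrac1{12}-\tfrac{13}3\sigma\big)\log2 .$$

**Theorem 1.** For every $\beta>0$, as $s\to\infty$,
$$\log\mathbb P_\beta((-s,s))=-\tfrac\gamma2s^2+(\gamma-1)s+(\sigma-\tfrac14)\log s+c_\beta+O\Big(\frac{\log s}s\Big).$$

Barnes's Stirling modular form satisfies $\log\rho_2(1,1/\gamma)=\frac34\log2\pi+\frac12\log\gamma-\mathsf K$. So this is the value conjectured in [Fo], where the variable is the gap length $2s$. For $\beta=1,2,4$ it gives the known values
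$$e^{c_\beta}=2^{7/24}e^{\frac32\zeta_{\rm R}'(-1)},\qquad 2^{1/12}e^{3\zeta_{\rm R}'(-1)},\qquad 2^{-4/3}e^{\frac32\zeta_{\rm R}'(-1)}.$$

For several gaps, let $R(z)=\prod_j(z-a_j)(z-b_j)$, with $\sqrt R\sim z^m$ in the upper half-plane $\mathbb H$. Let $P(z)=\prod_j(z-\zeta_j)$, with $\zeta_j\in(a_j,b_j)$, be the polynomial for which $w=P/\sqrt R$ has integral zero over each gap. Put $\mathcal M(z)=\operatorname{Im}\int_{a_1}^zw$.

For $j<m$ let $E_j=[b_j,a_{j+1}]$. Let $\omega_j$ be the harmonic measure of $E_j$, and $g$ the Green function, in the domain $(\mathbb C\setminus\mathbb R)\cup\Sigma$. Define
$$I_2=\frac1\pi\int_\Sigma\mathcal M,\qquad I_1=\sum_{j=1}^m\mathcal M(\zeta_j),\qquad \mathsf g=\sum_{i,j=1}^mg(\zeta_i,\zeta_j),$$
where $g(\zeta,\zeta)$ means $\lim_{z\to\zeta}(g(z,\zeta)+\log|z-\zeta|)$. For $j,l<m$ define
$$\nu_j=\frac1\pi\int_{E_j}w,\qquad d_j=\sum_{i=1}^m\omega_j(\zeta_i)-1,\qquad \mathsf C_{jl}=\frac1\pi\int_{\mathbb H}\nabla\omega_j\cdot\nabla\omega_l,$$
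$$\theta_\beta(x)=\sum_{l\in\mathbb Z^{m-1}}\exp\Big(-\frac{\pi^2}\gamma\langle l,\mathsf Cl\rangle+2\pi i\langle l,x\rangle\Big).$$
Let $\Delta_a,\Delta_b,\Delta_\zeta,\Delta$ be the absolute Vandermonde products of the $a_j$, the $b_j$, the $\zeta_j$, and all $2m$ endpoints. Let $\varpi=\prod_j|P(a_j)P(b_j)|$.

**Theorem 2.** For every $\beta>0$ and every $\Sigma$,
$$\mathbb P_\beta(s\Sigma)=C_\beta(\Sigma)\,s^{m(\sigma-\frac14)}\,e^{-\gamma I_2s^2+(\gamma-1)I_1s}\,\theta_\beta(s\nu-\kappa d)\Big(1+O\Big(\frac{\log s}s\Big)\Big),$$
where
$$C_\beta(\Sigma)=e^{mc_\beta}\,\frac{(\Delta_a\Delta_b)^{1/4}}{\varpi^{1/8}\,\theta_2(0)}\left(\frac{4^m\varpi^{3/2}}{e^{\mathsf g}\Delta_\zeta^2\Delta}\right)^{\sigma}.$$

No arithmetic condition on $\nu$ is needed. For $\beta=2$ and $m=2$ this is the formula of [FK]. For $\Sigma=(-1,1)$ we have $I_2=\frac12$, $I_1=\varpi=1$ and $e^{\mathsf g}=\Delta=2$, which gives Theorem 1.

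Now let $\delta=\alpha+i\lambda$ with $\alpha>-\frac12$. The circular Jacobi ensemble on $[-\pi,\pi)^N$ has density proportional to
$$\prod_{i<j}|e^{i\vartheta_i}-e^{i\vartheta_j}|^\beta\prod_i(1-e^{-i\vartheta_i})^\delta(1-e^{i\vartheta_i})^{\bar\delta}.$$
The points $N\vartheta_i/2$ converge in law to the Hua–Pickrell process, which is Sine$_\beta$ when $\delta=0$ [KS, LV]. For $\beta=2$ it is the determinantal process with the kernel $K^{(\alpha,-i\lambda)}$ of [XZZ].

Assume $0\in\Sigma$, and set
$$\mathsf L(V)=-4\operatorname{Re}\Big(\delta\int_0^{i\infty}\partial_zV\,dz\Big),\qquad \mathsf v_j=\mathsf L(\omega_j),\qquad H=\log|w|+\sum_jg(\cdot,\zeta_j).$$
Let $\chi=iQ/(z\sqrt R)$, where $Q=\lambda z^m+\cdots$ is the real polynomial for which $\operatorname{Res}_0\chi=\alpha$ and $\int_{E_j}\chi=0$ for $j<m$. Put
$$J=\lim_{y\to\infty}\Big(\int_0^{iy}\Big(\frac\alpha z-\chi\Big)dz-\bar\delta\log y\Big),$$
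$$M_\delta=\lim_{N\to\infty}N^{-|\delta|^2/\gamma}\prod_{j=0}^{N-1}\frac{\Gamma(1+j\gamma)\Gamma(1+j\gamma+2\alpha)}{|\Gamma(1+j\gamma+\delta)|^2}.$$

**Theorem 3.** If $0\in\Sigma$, the Hua–Pickrell gap probability of $s\Sigma$ is given by the formula of Theorem 2, with $\theta_\beta$ evaluated at $s\nu-\kappa d-\mathsf v/\beta$ and with the additional factor
$$\frac{(2s)^{-|\delta|^2/\gamma}}{M_\delta}\exp\Big(s\,\mathsf L(\mathcal M-\operatorname{Im}z)-\kappa\mathsf L(H)+\frac{\operatorname{Re}(\delta J)}\gamma+\frac{\langle\mathsf v,\mathsf C^{-1}\mathsf v\rangle}{4\gamma}\Big).$$

For $\beta=2$ this determines the constant left open in [XZZ]. It also shows that the coefficient of $\log s$ is always $-m/4-|\delta|^2$. For $\Sigma=(-1,1)$ one has $J=-\delta\log2$, which recovers [DKV].

### Method

We work with $N$ particles on a circle and fix the number of particles between consecutive gaps. We compute the derivatives of the partition function from loop equations, and deform to Selberg integrals. This follows the strategy of [DIKZ] for $\beta=2$, of Borot and Guionnet [BG] for macroscopic intervals, and the heuristic computation in [BEMN]. Macroscopic expansions such as those of [BG, CJV] do not apply here, because the gaps have size $s/N$ and $N\to\infty$ first.

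There are two main new ingredients. The first is a deterministic stability estimate (Lemmas 4 and 5). Combined with a moment argument in the style of Bourgade, Mody and Pain [BMP], it gives errors that are uniform in $N$. The second is a lattice inequality that controls the sum over particle numbers (§6).

## 2. The constrained gas

For $0<\epsilon\le1$ put $\mathfrak s(z)=\sin(\epsilon z)/\epsilon$ and $\mathfrak c(z)=\epsilon\cot(\epsilon z)$. At $\epsilon=0$ these mean $z$ and $1/z$. We have $\mathfrak c'=-\mathfrak s^{-2}=-\mathfrak c^2-\epsilon^2$ and
$$(\mathfrak c(z-x)-\mathfrak c(z-x'))\,\mathfrak c(x-x')=\mathfrak c(z-x)\mathfrak c(z-x')+\epsilon^2.\tag{1}$$

A *datum* on the circle $\mathbb R/\frac\pi\epsilon\mathbb Z$ consists of:

* the gaps $\Sigma$, whose complement $E$ is the union of the *bands* $E_1,\dots,E_{m-1}$ and $E_m=[b_m,a_1+\pi/\epsilon]$;
* particle numbers $n_1,\dots,n_m$;
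* charges $q_k\ge0$ at distinct points $Y=\{y_1,\dots,y_\ell\}\subset\Sigma$.

Put $N=\sum n_j+\sum q_k$ and $s=\epsilon N$. The endpoints and the $y_k$ are the *marked points*. The partition function is
$$Z=\frac1{\prod n_j!}\int_{\prod E_j^{n_j}}\prod_{i<j}|\mathfrak s(x_i-x_j)|^{\beta}\prod_{i,k}|\mathfrak s(x_i-y_k)|^{\beta q_k}\prod_{k<l}|\mathfrak s(y_k-y_l)|^{\beta q_kq_l}\,dx,$$
and $\mathbb E$ denotes the corresponding expectation.

**Equilibrium measure.** Let $\mathcal P_d$ be the span of $\mathfrak s(z)^j\cos(\epsilon z)^{d-j}$, $0\le j\le d$. A nonzero element has at most $d$ zeros per period. Put
$$R=\prod_j\mathfrak s(z-a_j)\mathfrak s(z-b_j),\qquad A=\prod_k\mathfrak s(z-y_k),\qquad P_0=A\prod_j\mathfrak s\big(z-\tfrac{a_j+b_j}2\big).$$
Choose $\sqrt R$ in $\mathbb H$ so that $P_0/(A\sqrt R)\to1$ at $i\infty$, and continue it through the gaps.

For arbitrary real $n_j,q_k$ there is a unique function
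$$W_*=\frac{-iP_*}{A\sqrt R},\qquad P_*\in sP_0+\mathcal P_{m+\ell-2}\ \text{ real},\tag{2}$$
with residue $q_k$ at $y_k$ and $\frac1{2\pi i}\oint_{E_j}W_*=n_j$ for $j<m$. Indeed, a solution of the homogeneous system vanishes on $Y$ and somewhere in each $E_j$, $j<m$, so it is zero.

We have $W_*(z)=\int\mathfrak c(z-x)\,d\mu(x)$, where $\mu=\rho\,dx+\sum q_k\delta_{y_k}$ has mass $n_j$ on $E_j$ and constant logarithmic potential on each band.

Let $\mathcal E(\mu)=\iint_{x\ne x'}\log|\mathfrak s(x-x')|\,d\mu\,d\mu$. This form is negative on neutral measures of finite energy. So $\mu$ maximizes it among signed measures with the same atoms and band masses. Consequently, derivatives with respect to the marked points can be computed by pushing $\mu$ forward along a vector field. Taking the field $\mathfrak c(z-\cdot)$ and using (1),
$$\sum_p\mathfrak c(z-p)\,\partial_p\mathcal E(\mu)=W_*^2+s^2+\sum_kq_k^2\mathfrak c'(z-y_k)=:T_*/\gamma.\tag{3}$$
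In particular $\partial_p\mathcal E(\mu)=\operatorname{Res}_pW_*^2$ for each marked point $p$.

**Shapes.** The function $W_*/s$ depends only on the *shape*
$$(\epsilon,a,b,y,n_1/s,\dots,n_{m-1}/s,q/s).$$
Among shapes we also allow $\epsilon=0$ and bands of length zero. The linear system defining (2) remains nondegenerate, so $P_*/s$ depends smoothly on the shape.

Call a shape *regular* if all $q_k\ge0$ and $P_*/P_0>0$ on $E$. Equivalently, $\mu\ge0$ and $P_*$ has no zero on $E$. Subject to $q_k\ge 0$, this is an open condition. This is also true at $\epsilon=0$, because $P_*/(sP_0)=1+O(|\mathfrak s(x)|^{-2})$ far from $\Sigma$.

**Loop equations.** Put
$$\widehat W(z)=\sum_i\mathfrak c(z-x_i),\qquad W=\widehat W+\sum_kq_k\mathfrak c(z-y_k),\qquad u=W-W_*,\qquad \widehat W_*=\widehat W-u.$$
Move all particles and marked points along a periodic vector field $\xi$. Let $D(\xi)$ be the logarithmic derivative of the integrand of $Z$, including the Jacobian term $\sum\xi'(x_i)$. A change of variables gives $\mathbb ED(\xi)=\sum_p\xi(p)\partial_p\log Z$. If $\xi$ vanishes at all marked points, it also gives
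$$\mathbb E[D(\xi)G]=-\mathbb E[\nabla_\xi G],\qquad\nabla_\xi=\sum_i\xi(x_i)\partial_{x_i},\tag{4}$$
for smooth $G$. Complex fields are allowed, by linearity.

Fix a marked point $p_0$ and let $\xi_z(x)=\mathfrak c(z-x)-\mathfrak c(z-p_0)$. Since $D(1)=0$, (1) gives
$$T(z):=D(\xi_z)=T_*+\gamma(W^2-W_*^2)+(\gamma-1)\widehat W',\qquad \mathbb ET(z)=\sum_p\mathfrak c(z-p)\,\partial_p\log Z.\tag{5}$$

Let $\mathcal R=\mathcal P_{2m+\ell-2}/(AR)$. For a datum, this is the space of periodic meromorphic functions that vanish at $\pm i\infty$ and whose only singularities are simple poles at marked points. It contains $T_*$ and $\mathbb ET$.

## 3. Estimates uniform in $N$

In this section $s\ge1$, and the shape ranges over a compact set of regular shapes. Constants depend only on this set and on $\beta$.

Let
$$U=\{a_1<\operatorname{Re}z<b_m,\ |\operatorname{Im}z|<2\}\setminus E,\qquad K=\{z\in U:\operatorname{dist}(z,\partial U)\ge\eta\},$$
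where $\eta>0$ is small. The boundary $\partial K$ consists of a rectangle and curves $\mathcal C_j$ around the bands $E_j$, $j<m$. Write $\|\cdot\|$ for the norm of $L^1(\partial K)$. Let $\mathcal H$ be the space of functions holomorphic on $K$ with zero integral over every $\mathcal C_j$. Since the particle numbers are fixed, $u\in\mathcal H$.

Put $z_0=\frac{a_1+b_m}2+i$ and $X=s+|W(z_0)|$. For $z\in\partial K$ and $x\in E\cup Y$,
$$|\mathfrak s(z-x)|^{-2}\asymp|\mathfrak s(z_0-x)|^{-2}\asymp-\operatorname{Im}\mathfrak c(z_0-x).$$
Comparing $W(z)$ with $W(z_0)$ term by term, we get
$$|W(z)|+\sum_i\big(|\mathfrak c'(z-x_i)|+|\mathfrak c''(z-x_i)|\big)\le CX\qquad(z\in\partial K).\tag{6}$$

**Lemma 4.** Fix $M$, and then let $\eta$ be small enough. Let $h=W_*/s+h_1$, where $h_1$ is holomorphic off $E\cup Y$, is real on $\Sigma\setminus Y$, has $\operatorname{Im}h_1\le0$ in $\mathbb H$, and satisfies $|h_1(z_0)|\le M$. Then $|h|\asymp1$ on $\partial K$, and there is a projection $\Pi_h:L^1(\partial K)\to\mathcal R$ of uniformly bounded norm such that:

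1. $\Pi_h(h\mathcal H)=0$;
2. if $Af$ is holomorphic on $K$, then $(f-\Pi_hf)/h\in\mathcal H$.

*Proof.* The admissible pairs (shape, $h$) form a compact family, by normality.

Just to the right of $a_j$ we have $W_*/s\ge c(x-a_j)^{-1/2}$, while $h_1\ge-C$ because $h_1$ is decreasing. So for small $\eta$ we have $h\ge1$ on $(a_j,a_j+2\eta]$, and similarly $h\le-1$ on $[b_j-2\eta,b_j)$.

The function $h$ has no nonreal zeros. In the gaps it decreases strictly between its poles, which are simple and lie in $Y$. Hence $Ah$ has exactly $m+\ell$ zeros in $K$, counted with multiplicity, and all lie in $\Sigma$. By compactness, $|h|\asymp1$ on $\partial K$.

Consider the $2m+\ell-1=\dim\mathcal R$ functionals
$$f\mapsto\oint_{\partial K}z^k\,\frac fh\,dz\quad(0\le k<m+\ell),\qquad f\mapsto\oint_{\mathcal C_j}\frac fh\,dz\quad(j<m).$$
They annihilate $h\mathcal H$. Conversely, suppose that they annihilate $f$ and that $Af$ is holomorphic on $K$. Then $f/h$ has at most $m+\ell$ poles in $K$, and its first $m+\ell$ moments vanish. So it has no poles, and $f/h\in\mathcal H$.

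It remains to show that the functionals are independent on $\mathcal R$. They then define $\Pi_h$, and compactness bounds its norm.

Suppose they annihilate $r=Q/(AR)$. We may take $Q$ real. By the previous paragraph, $Q$ vanishes at the $m+\ell$ zeros of $Ah$. We claim that it also vanishes somewhere on each $E_j$, $j<m$. This gives $2m+\ell-1$ zeros, so $Q=0$.

If $E_j$ is a point, then $h$ has a simple pole there, and the claim follows from the residue theorem. Otherwise, suppose $Q\ne0$ on $E_j$. Up to sign,
$$\frac rh=\frac{\phi(z)}{h(z)(z-b_j)(z-a_{j+1})},$$
with $\phi$ holomorphic inside $\mathcal C_j$ and positive on $E_j$. Since $1/h$ maps $\mathbb H$ to itself, inside $\mathcal C_j$ it equals $\int_{E_j}\frac{d\mathfrak m(x)}{x-z}$ plus a holomorphic function, with $\mathfrak m\ge0$. Also $\mathfrak m\ne0$, since $\operatorname{Im}(1/h)>0$ almost everywhere on $E_j$.

Replace $b_j$ and $a_{j+1}$ in the denominator by $b_j-t$ and $a_{j+1}+t$, for small $t>0$. Then $\frac1{2\pi i}\oint_{\mathcal C_j}$ is the sum of two positive residues and of
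$$\int\frac{\phi(x)\,d\mathfrak m(x)}{(x-b_j+t)(a_{j+1}+t-x)}.$$
This stays bounded away from zero as $t\downarrow0$, which contradicts $\oint_{\mathcal C_j}r/h=0$. ∎

**Lemma 5.** For small $\eta$ and every configuration of particles,
$$X\|u\|\le C\inf_{r\in\mathcal R}\|W^2-W_*^2-r\|.$$

*Proof.* Fix a small disc $\mathbb D$ about $z_0$. We claim that there is $M$ such that $X\ge Ms$ implies
$$\sup_{\mathbb D}|W^2-W_*^2-r|\ge X^2/M\qquad\text{for all }r\in\mathcal R.$$

If not, take a sequence of counterexamples with $M\to\infty$. Along a subsequence the shapes converge, and $W/X$ converges to a function $\tilde W$ with $|\tilde W(z_0)|=1$ and $\tilde W^2\in\mathcal R$. The mass in $(a_1,b_m)$ is $O(s)=o(X)$. So $\tilde W$ is holomorphic, real and monotone on all of $(a_1,b_m)$. Therefore
$$\tilde W^2=\frac{c}{\mathfrak s(z-a_1)\mathfrak s(z-b_m)},\qquad c\ne0.$$
But a continuous monotone function that is unbounded at both ends of an interval has a zero. This contradiction proves the claim.

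If $X\ge Ms$, apply Cauchy's formula to $A(W^2-W_*^2-r)$. The claim gives $\|W^2-W_*^2-r\|\ge cX^2$, while $\|u\|\le CX$ by (6).

If $X\le Ms$, apply Lemma 4 to $h=(W+W_*)/s$. Then $shu=(1-\Pi_h)(W^2-W_*^2-r)$, and the estimate follows. ∎

From now on $\Pi=\Pi_{W_*/s}$. Define deterministic functions $u_0\in\mathcal H$ and $\mathcal V(\cdot,z')\in\mathcal H$ by
$$2\gamma W_*u_0=-(\gamma-1)(1-\Pi)\widehat W_*',\qquad 2\gamma W_*(z)\mathcal V(z,z')=(1-\Pi)\int\xi_z(x)\,\mathfrak c'(z'-x)\rho(x)\,dx,\tag{7}$$
where $\Pi$ acts in $z$. Both are $O(1)$ and depend smoothly on the shape. Put
$$\mathcal T=T_*+(\gamma-1)\widehat W_*'+\gamma\mathcal V(z,z)+\gamma u_0^2+(\gamma-1)u_0'.$$

**Proposition 6.** We have $\mathbb E\sup_K|u|^4\le C$ and $\|\mathbb ET-\Pi\mathcal T\|\le C/s$.

*Proof.* Let $\mathcal N=(1-\Pi)T$. By (5), (6) and Lemma 5,
$$X\|u\|\le C(\|\mathcal N\|+X).$$
Cauchy's formula gives $X\le C(s+\|u\|)$. Hence $X^2\le C(s^2+\|\mathcal N\|)$.

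For $z\in\partial K$ we have $\mathcal N(z)=D(\tilde\xi_z)$, where $\tilde\xi_z(x)=(1-\Pi)\xi_z(x)$. This field is bounded on $E$. It vanishes at each marked point $p$, because $z\mapsto\xi_z(p)$ belongs to $\mathcal R$. By (6), the derivatives of $\mathcal N(z)$ and its conjugate along $\tilde\xi_z$ are $O(X^2)$.

Apply (4) with $G=\mathcal N(z)\overline{\mathcal N(z)}^2$. This gives $\mathbb E|\mathcal N(z)|^4\le C\,\mathbb E[|\mathcal N(z)|^2X^2]$. Therefore
$$\mathbb E\|\mathcal N\|^4\le C\,\mathbb EX^4\le Cs^4+C\,\mathbb E\|\mathcal N\|^2.$$
It follows that $\mathbb E\|\mathcal N\|^4\le Cs^4$, and so $\mathbb E\|u\|^4\le C$. Using this with $\eta/2$ in place of $\eta$, Cauchy's formula bounds $u$ and its derivatives on $K$.

By (5) and (7),
$$\mathcal N=2\gamma W_*(u-u_0)+(1-\Pi)\big(\gamma u^2+(\gamma-1)u'\big).\tag{8}$$
Since $\mathbb E\mathcal N=0$ and $|W_*|\asymp s$ on $\partial K$, we get $\mathbb Eu=u_0+O(1/s)$, and likewise for derivatives.

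Next apply (4) with $G=u(z')$:
$$\mathbb E[\mathcal N(z)u(z')]=(1-\Pi)\,\mathbb E\sum_i\xi_z(x_i)\mathfrak c'(z'-x_i).$$
By (1), the sum differs from the integral in (7) by
$$\partial_{z'}\big[(u(z)-u(z'))\mathfrak c(z'-z)\big]-\mathfrak c(z-p_0)u'(z'),$$
which has bounded expectation. Together with (8) this gives
$$\mathbb E[u(z)u(z')]=u_0(z)u_0(z')+\mathcal V(z,z')+O(1/s).$$
Finally, $\mathbb ET=\Pi\mathbb ET$, and $\Pi$ annihilates the term $2\gamma W_*u$ of $T$. Inserting the two moment formulas proves the second assertion. ∎

## 4. Integrating the loop equation

Take a regular datum with all $q_k>0$. Then $W_*$ has exactly one zero in each component of $\Sigma\setminus Y$. Let $\zeta$ run over these zeros, with $e_\zeta=1$, and over $Y$, with $e_\zeta=-1$. In this section $p$ runs over the endpoints. Then
$$W_*^2=-\frac{s^2}R\prod_\zeta\mathfrak s(z-\zeta)^{2e_\zeta}.\tag{9}$$
Define:

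* $\mathcal S=\int\rho\log\rho$, $\ \mathfrak a_p=|\operatorname{Res}_pW_*^2|$, and $\Delta=\prod_{p<p'}|\mathfrak s(p-p')|$.
* $\mathcal G=\mathcal E(\tilde\mu)$, where $\tilde\mu$ is the neutral equilibrium measure (2) with atoms $e_\zeta$ at the points $\zeta$ and mass $-1$ on each band. Its transform is $\psi(z)=\int\mathfrak c(z-x)\,d\tilde\mu(x)$.
* $\mathcal G_0=\mathcal E\big(\sum_\zeta e_\zeta\delta_\zeta-\frac12\sum_p\delta_p\big)$.
* $\tau=\Delta^{-1/8}\mathsf A^{-1/2}$, where
$$\mathsf A=\pi^{1-m}\int_{E_1\times\dots\times E_{m-1}}\prod_{i<j}|\mathfrak s(x_i-x_j)|\prod_i\frac{dx_i}{\sqrt{|R(x_i)|}}.$$

Set
$$F=\gamma\mathcal E(\mu)+(\gamma-1)\mathcal S+\log\tau+\Big(\frac\sigma4-\frac1{16}\Big)\sum_p\log\mathfrak a_p+\sigma(\mathcal G-\mathcal G_0).$$
Here $\tau$ is a power of the Bergman tau function [KK]. Similar expressions occur in formal expansions of $\beta$-ensembles [Ch].

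**Proposition 7.** At each marked point, the residue of $\Pi\mathcal T$ equals the partial derivative of $F$ with respect to that point.

*Proof.* Move the marked points, keeping $\epsilon,n,q$ fixed. A dot denotes the time derivative. We must show that $\dot F$ equals the sum of the residues of $\Pi\mathcal T$, weighted by the velocities.

**A transport field.** The function $\dot W_*$ has zero period around each band. So near each band it has a primitive that changes sign across the band, as $W_*$ does. Write this primitive as $-vW_*$. By regularity, $v$ is holomorphic near $E$. It is real on $E$ and satisfies $v(p)=\dot p$.

The equation $\dot W_*+(vW_*)'=0$ says that $v$ transports $\rho$. Since $\pi^2\rho^2\sim\mathfrak a_p/|x-p|$ near $p$, we obtain
$$\dot{\mathcal S}=-\int v'\rho,\qquad \frac d{dt}\log\mathfrak a_p=-v'(p).\tag{10}$$

Let $f$ be periodic and holomorphic off $E\cup Y$, with at most simple poles on $Y$, and vanishing at $\pm i\infty$. Put
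$$\Lambda(f)=\frac1{2\pi i}\oint_Evf\,dz+\sum_k\dot y_k\operatorname{Res}_{y_k}f,$$
where the contour lies close to $E$. On $\mathcal R$, this is the weighted sum of residues. We claim that $\Lambda(f)=\Lambda(\Pi f)$.

By Lemma 4, $(f-\Pi f)/W_*$ is holomorphic off $E$, vanishes at $\pm i\infty$, and has zero periods. So it equals $\phi'$, with $\phi$ single-valued off $E$. Integration by parts and the residue theorem give
$$\frac1{2\pi i}\oint_EvW_*\phi'=\frac1{2\pi i}\oint_E\dot W_*\phi=-\sum_kq_k\dot y_k\phi'(y_k).$$
Thus $\Lambda(W_*\phi')=0$, which proves the claim. It remains to compute $\Lambda(\mathcal T)$.

**Leading terms.** By (3) and (10), $\Lambda(T_*)=\gamma\dot{\mathcal E}$ and $\Lambda(\widehat W_*')=\dot{\mathcal S}$.

**Variance term.** Glue two copies of the cylinder, compactified at $\pm i\infty$, along $E$. Let $z\mapsto z^*$ exchange the sheets. Let $B(z,z')\,dz\,dz'$ be the symmetric fundamental bidifferential with zero periods around the bands [Fa]. It satisfies $B(z,z')+B(z^*,z')=\mathfrak s(z-z')^{-2}$. We claim that
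$$\gamma\mathcal V(z,z')=-B(z^*,z').$$
The right side lies in $\mathcal H$. Moreover,
$$-2W_*(z)B(z^*,z')=W_*(z)\big(B(z,z')-B(z^*,z')\big)-W_*(z)\,\mathfrak s(z-z')^{-2}$$
has the same jump across $E$ as the integral in (7). Their difference therefore lies in $\mathcal R$, and this characterizes $\mathcal V$.

In the coordinate $t=\sqrt{z-p}$, write the bidifferential as $((t-t')^{-2}+B_p+\cdots)\,dt\,dt'$. Then
$$\gamma\mathcal V(z,z)=\frac1{16(z-p)^2}+\frac{B_p}{4(z-p)}+O(1).$$

To find $B_p$, note that $\mathsf A$ is proportional to the determinant of the band periods of the holomorphic differentials $\phi_k\,dz/\sqrt R$, for any fixed basis $(\phi_k)$ of $\mathcal P_{m-2}$. Take
$$\phi_k=\mathfrak s(z-p)^k\cos(\epsilon(z-p))^{m-2-k},$$
frozen at the current value of $p$. Differentiation in $p$ multiplies each differential by $\frac12\mathfrak c(z-p)$. For $k\ge1$ this produces $\frac12\phi_{k-1}$, which does not contribute to the trace.

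For $k=0$, remove the double pole by subtracting a multiple of the bidifferential evaluated at $p$, namely $(t^{-2}+B_p+\cdots)\,dt$. This does not change the periods. Evaluating what remains at $t=0$ gives the coefficient of $\phi_0$:
$$\partial_p\log\mathsf A=-\tfrac14\sum_{p'\ne p}\mathfrak c(p-p')-\tfrac12B_p.$$
For $m=1$ this holds with $\mathsf A=1$, since the bidifferential at $p$ is then proportional to $dz/(\mathfrak s(z-p)\sqrt R)$. Hence $B_p/4=\partial_p\log\tau$. By (10),
$$\Lambda(\gamma\mathcal V(z,z))=\frac d{dt}\Big(\log\tau-\frac1{16}\sum_p\log\mathfrak a_p\Big).$$

**Mean term.** Let
$$L=W_*'/W_*=\sum_\zeta e_\zeta\mathfrak c(z-\zeta)-\tfrac12\sum_p\mathfrak c(z-p).$$
Then $u_0=\kappa(\psi-L)$. Indeed, this function lies in $\mathcal H$, and
$$2\gamma\kappa W_*(\psi-L)+(\gamma-1)\widehat W_*'=(\gamma-1)\Big(W_*\psi-\sum_kq_k\mathfrak c'(z-y_k)\Big)\in\mathcal R.$$
Therefore
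$$\gamma u_0^2+(\gamma-1)u_0'=\sigma\big[(\psi^2+L^2-2L')+2W_*(\psi/W_*)'\big].\tag{11}$$

The first part of the bracket is meromorphic across $E$. Its contribution to $\Lambda$ is
$$\sum_p\Big(\dot p\operatorname{Res}_p\psi^2-\tfrac34v'(p)-\dot pL_p\Big),\qquad L_p=\sum_\zeta e_\zeta\mathfrak c(p-\zeta)-\tfrac12\sum_{p'\ne p}\mathfrak c(p-p').$$
After an integration by parts, the second part contributes
$$\frac2{2\pi i}\oint_E\frac{\dot W_*}{W_*}\psi=\sum_\zeta\big(\dot\zeta\operatorname{Res}_\zeta\psi^2-2e_\zeta\Omega_\zeta\big),$$
where
$$\Omega_\zeta=\tfrac12\sum_p\dot p\,\mathfrak c(\zeta-p)-\sum_{\zeta'\ne\zeta}e_{\zeta'}\dot\zeta'\,\mathfrak c(\zeta-\zeta').$$

By (3) applied to $\tilde\mu$, the residues of $\psi^2$ add up to $\dot{\mathcal G}$. The terms containing $\mathfrak c(p-\zeta)$ cancel. With $\mathcal G_1=\mathcal E(\sum e_\zeta\delta_\zeta)$, the total is the derivative of
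$$\mathcal G+\tfrac34\sum_p\log\mathfrak a_p+\tfrac12\log\Delta-\mathcal G_1.$$
By (9),
$$\mathcal G_1-\tfrac12\log\Delta=\mathcal G_0+\tfrac12\sum_p\log\mathfrak a_p-2m\log s.$$
So $\Lambda$ applied to (11) is the derivative of $\sigma(\mathcal G-\mathcal G_0+\frac14\sum\log\mathfrak a_p)$. Adding all the terms gives $\Lambda(\mathcal T)=\dot F$. ∎

## 5. The constant

Put
$$c'=\gamma\log(2\pi\gamma)+1-\gamma-\log\Gamma(1+\gamma),\qquad c''=c_\beta+\tfrac12\log\gamma+\sigma\log4,$$
and define the *defect* of a datum by
$$\mathcal D=\log Z-F-c'\sum_jn_j-mc''.$$
For a system of charges with no bands we set $\mathcal S=0$ and $\tau=1$. Then $\log Z=\gamma\mathcal E$ and $\mathcal G=\mathcal G_0$, so $\mathcal D=0$.

The defect is invariant under translations, and under the dilations $x\mapsto tx$, $\epsilon\mapsto\epsilon/t$. Indeed, $\log Z$ and $\gamma\mathcal E+(\gamma-1)\mathcal S$ change by the same amount, while $\tau$, $\mathfrak a_p$ and $e^{\mathcal G-\mathcal G_0}$ are homogeneous of degrees $-m/8$, $-1$ and $m/2$.

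On a compact set of regular shapes, Propositions 6 and 7 give
$$|\partial_p\mathcal D|\le\frac C{s\,r_p}\tag{12}$$
for each marked point $p$. Here $r_p$ is the distance on the circle from $p$ to the nearest other marked point.

**Lemma 8.** Let $S_n=\frac1{n!}\int_{[0,1]^n}\prod_{i<j}|x_i-x_j|^\beta dx$ and $e_n=\gamma n(n-1)+n$. Then
$$\log S_n=-e_n\log4+(\gamma-1)n\log\frac n\pi+c'n+(\sigma-\tfrac14)\log n+c_\beta+\tfrac12\log\gamma+O(1/n).$$

*Proof.* Let $\Phi(n)=\sum_{j=1}^n\log\Gamma(1+j\gamma)$. Selberg's formula [FW] reads
$$\log S_n=2\Phi(n-1)+\Phi(n)+\Phi(n-2)-\Phi(2n-2)-\sum_{j=n-1}^{2n-2}\log(1+j\gamma)-\log n!-n\log\Gamma(1+\gamma).$$
All expansions below hold up to $O(1/n)$. Summing the definition of $\varrho$, and using
$$\sum_{j\le n}j\log j=\big(\tfrac{n^2+n}2+\tfrac1{12}\big)\log n-\tfrac{n^2}4+\tfrac1{12}-\zeta_{\rm R}'(-1),$$
we get
$$\Phi(n)=\tfrac\gamma2n(n+1)\log(\gamma n)-\tfrac{3\gamma}4n^2-\tfrac{\gamma+1}2n+\tfrac n2\log(2\pi\gamma n)+\tfrac{4\sigma+5}{12}\log n+\mathsf K+\tfrac14\log2\pi.$$
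The four $\Phi$ terms therefore add up to
$$\begin{aligned}&-\gamma n^2\log4+\gamma n\log(8\gamma n)+n\log(\pi\gamma n)-(\gamma+1)n+(\sigma+\tfrac14)\log n\\&\qquad+3\mathsf K-\log\gamma-\tfrac14\log2\pi+(\tfrac7{12}-\tfrac\sigma3-\gamma)\log2.\end{aligned}$$
The sum over $j$ equals $n\log(4\gamma n)-n+(\frac1\gamma-\frac32)\log2$. Stirling's formula and $\gamma+1/\gamma=4\sigma+2$ finish the proof. ∎

**Lemma 9.** Shrink a band carrying $n\asymp s$ particles to its centre $y$, through a compact set of regular shapes. Let $\mathcal D'$ be the defect of the datum in which this band is replaced by a charge $n$ at $y$. Then $\mathcal D=\mathcal D'+O(\log s/s)$.

*Proof.* Let $r$ be the length of the band. First let $r\to0$ with everything else fixed. Primes refer to the reduced datum. Clearly $Z\sim r^{e_n}S_nZ'$.

By (2), on the small band $\mu$ and $\tilde\mu$ become arcsine laws of masses $n$ and $-1$. Elsewhere they converge to $\mu'$ and $\tilde\mu'$. Thus, up to $o(1)$,
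$$\mathcal E=\mathcal E'+n^2\log\tfrac r4,\qquad \mathcal S=\mathcal S'+n\log\tfrac n\pi-n\log\tfrac r4,$$
$$\mathcal G=\mathcal G'+\log\tfrac r4,\qquad \mathcal G_0=\mathcal G_0'+\tfrac12\log r.$$
At the two ends of the band $\mathfrak a_p\sim n^2/r$, and the other $\mathfrak a_p$ converge.

We use the lemma only for a band $E_j$ with $j<m$, or for $m=1$. In the first case, if $\tilde R$ is the function $R$ of the reduced datum, then $\Delta\sim r\Delta'|\tilde R(y)|^2$ and $\mathsf A\to\mathsf A'|\tilde R(y)|^{-1/2}$. In both cases $\tau\sim r^{-1/8}\tau'$. Hence
$$F-F'=e_n\log\tfrac r4+(\gamma-1)n\log\tfrac n\pi+(\sigma-\tfrac14)\log n-\sigma\log4+o(1).$$
By Lemma 8, $\mathcal D$ has a finite limit as $r\to0$, equal to $\mathcal D'+O(1/n)$.

By (12), $\mathcal D$ varies by $O(\log s/s)$ over the range $r\ge s^{-3}$. For smaller $r$, rescale the particles of the band about $y$. The field on the band due to all other particles and charges is $O(X)$, and $\mathbb EX=O(s)$. So
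$$r\partial_r\log Z=e_n+O(rs^2).$$
By Proposition 7,
$$r\partial_rF=\frac1{2\pi i}\oint(z-y)\,\Pi\mathcal T\,dz,$$
over a fixed small circle about $y$. The function $s^{-2}\Pi\mathcal T$ on this circle is smooth in the shape and in $1/s$, including at $r=0$. Thus $r\partial_r\mathcal D=\text{const}+O(rs^2)$. The constant is zero because $\mathcal D$ has a finite limit. So the range $r\le s^{-3}$ contributes $O(1/s)$. ∎

**Lemma 10.** Take $\epsilon=0$, no charges, and fixed $n_j/s=\nu_j>0$ for $j<m$. The set of endpoints giving regular shapes with nondegenerate bands is open and connected.

*Proof.* Openness was noted in §2. For such a shape, $\Theta(z)=\int_{a_1}^ziW_*/s$ has $\operatorname{Re}\Theta'>0$ in $\mathbb H$, so it is univalent there.

It maps each $E_j$, $j<m$, to a horizontal floor of length $\pi\nu_j$. It maps each gap to a vertical path that rises from one floor to a tip and descends to the next floor. The two unbounded floors both have height $0$, because $\Theta'=1+O(z^{-2})$.

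The heights of the $m-1$ floors and $m$ tips lie in the open convex subset of $\mathbb R^{2m-1}$ where each tip is above both adjacent floors. Conversely, by the Riemann mapping theorem and the Schwarz–Christoffel formula, each such choice of heights arises from a regular shape, unique up to translation. By invariance of domain, this continuous bijection is a homeomorphism. ∎

**Proposition 11.** Fix $\Sigma$ and take no charges. If $s$ is large, and $\epsilon=s/N$ and $\max_{j<m}|n_j/s-\nu_j|$ are small enough, then $\mathcal D=O(\log s/s)$. The estimate is uniform in $N$ and $n$, and locally uniform in $\Sigma$.

*Proof.* Fix $-1<y_1<\dots<y_{m-1}<1$. Consider shapes with the single gap $(-t,t)$, where $1\le t\le\pi/2$ and $0\le\epsilon\le1$, and with charges at the $y_k$. For these shapes,
$$\frac{P_*}{sP_0}=1+O\Big(\sum q_k/s\Big)\quad\text{uniformly on }E.$$
So they form a compact set of regular shapes if $\sum q_k/s$ is at most a small constant.

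By dilation, for a large fixed $L_0$, the shape with $\epsilon=0$, gap $(-L_0,L_0)$ and charges $s\nu_k$ at $L_0y_k$ is regular. It stays regular when the charges are spread into short bands. We now deform our datum in four steps.

1. By Lemma 10, move the endpoints along a fixed polygonal path of regular shapes, from $\Sigma$ to this configuration of short bands. The path remains regular for small $\epsilon$ and for $n/s$ near $\nu$. By (12), $\mathcal D$ changes by $O(1/s)$.

2. Shrink the short bands to charges, one at a time. By Lemma 9, $\mathcal D$ changes by $O(\log s/s)$.

3. Dilate so that the gap is $(-1,1)$; now $\epsilon=L_0s/N$. Increase $\epsilon$ to $1$, keeping the marked points and all masses fixed. By dilation invariance and (12),
$$\epsilon\,\partial_\epsilon\mathcal D=\sum_pp\,\partial_p\mathcal D=O\big(1/(\epsilon N)\big).$$
Integrating, $\mathcal D$ changes by $O(1/s)$.

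4. With $\epsilon=1$, let $t$ increase from $1$ to $\pi/2$. This shrinks the last band. By Lemma 9, $\mathcal D$ changes by $O(\log N/N)$.

No bands remain, so the final defect is zero. ∎

## 6. Proof of Theorem 2

Use the coordinate $x=\vartheta/(2\epsilon)$, with $\epsilon=s/N$, for the circular $\beta$-ensemble. Let $\mathsf p_n$ be the probability that $\Sigma$ is empty and that $E_j$ contains $n_j$ points for each $j<m$. Then $\mathsf p_n=Z/Z^\circ$, where $Z^\circ$ is the partition function on the whole circle.

Let $\rho^\circ=s/\pi$. Dyson's integral [FW] says that the mean of $\prod_{i<j}|e^{i\vartheta_i}-e^{i\vartheta_j}|^\beta$ over the torus is $\Gamma(1+\gamma N)/\Gamma(1+\gamma)^N$. With Stirling's formula it gives
$$\log Z^\circ=\gamma\mathcal E(\rho^\circ)+(\gamma-1)N\log\rho^\circ+c'N+\tfrac12\log\gamma+O(1/N).$$

### The limit $N\to\infty$

Let $k=n-s\nu\in\mathbb R^{m-1}$ with $|k|\le\log^2s$, and let $V=\operatorname{Re}\int_{a_1}^zW_*$. Since $\frac1\pi\int_{E_j}\partial_y\omega_l=-\mathsf C_{jl}$, at $\epsilon=0$ we have
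$$V=s\mathcal M+\langle t,\omega\rangle,\qquad t=-\mathsf C^{-1}k.$$

*Energy.* The potential of $\rho^\circ$ is constant, and $V=0$ on $E_m$. So
$$\mathcal E(\rho)-\mathcal E(\rho^\circ)=\int_{a_1}^{b_m}V(\rho-\rho^\circ),$$
which is continuous at $\epsilon=0$. Green's identity for $\omega_l$ and $\mathcal M-\operatorname{Im}z$ in $\mathbb H$ gives $\int_{\mathbb R}\omega_l=\pi\nu_l$. The limit is therefore $-I_2s^2-\langle k,\mathsf C^{-1}k\rangle$.

*Entropy.* The quantity $\mathcal S-N\log\rho^\circ=\int_E\rho\log(\rho/\rho^\circ)$ converges by dominated convergence. At $\epsilon=0$ put $\tilde w=iW_*/s$. The function $\tilde w\log\tilde w$ is holomorphic in $\mathbb H$ and is $O(z^{-2})$, so its integral over $\mathbb R$ vanishes. Taking real parts shows that the limit is
$$\frac12\int_\Sigma|V'|=\sum_j\max_{[a_j,b_j]}V-\sum_lt_l=I_1s-\langle d,\mathsf C^{-1}k\rangle+O(|k|^2/s).$$

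*Remaining terms.* Apart from the factor $s^2$ in $\mathfrak a_p$, these depend smoothly on the shape. So we may set $k=0$, at a cost $O(|k|/s)$. Then
$$\prod_p\mathfrak a_p=s^{4m}\varpi^2\Delta^{-2},\qquad e^{\mathcal G_0}=\Delta_\zeta^2\Delta^{1/2}\varpi^{-1}.$$
The potential of $\tilde\mu$, normalized to vanish on $E_m$, tends to $-\sum_jg(\cdot,\zeta_j)-\langle\mathsf C^{-1}d,\omega\rangle$. Integrating it against $\tilde\mu$, without self-interactions, gives $\mathcal G\to-\mathsf g-\langle d,\mathsf C^{-1}d\rangle$.

The terms involving $\mathsf C^{-1}$ form a perfect square. So Proposition 11 yields, for all $N\ge N_0(s)$,
$$\mathsf p_n=C'\,s^{m(\sigma-\frac14)}\exp\Big(-\gamma I_2s^2+(\gamma-1)I_1s-\gamma\big\langle k+\kappa d,\mathsf C^{-1}(k+\kappa d)\big\rangle+O\Big(\frac{\log s+|k|^2}s\Big)\Big),\tag{13}$$
where
$$C'=e^{mc_\beta}\,\gamma^{\frac{m-1}2}\,\mathsf A^{-1/2}\,\varpi^{-1/8}\Big(\frac{4^m\varpi^{3/2}}{e^{\mathsf g}\Delta_\zeta^2\Delta}\Big)^\sigma.$$

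### The other particle numbers

Let $m\ge2$. Lift a configuration to an increasing sequence with $x_{i+N}=x_i+\pi/\epsilon$. Its density $\varphi(x_1,\dots,x_N)$ is a product of log-concave functions of the differences $x_j-x_i\in(0,\pi/\epsilon)$. Hence
$$\varphi(x)\varphi(x')\le\varphi(x\vee x')\varphi(x\wedge x'),$$
where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum.

For $\mathbf h\in\mathbb Z^m$ let
$$\mathcal B_{\mathbf h}=\{x:\ x_{h_j}\le a_j\text{ and }x_{h_j+1}\ge b_j\text{ for all }j\},\qquad Z(\mathbf h)=\int_{\mathcal B_{\mathbf h}}\varphi.$$
Then $Z(\mathbf h)$ is the partition function with $n_j=h_{j+1}-h_j$. In particular it is unchanged by adding a constant to $\mathbf h$.

If $x\in\mathcal B_{\mathbf h}$ and $x'\in\mathcal B_{\mathbf h'}$, then $x\vee x'\in\mathcal B_{\mathbf h\wedge\mathbf h'}$ and $x\wedge x'\in\mathcal B_{\mathbf h\vee\mathbf h'}$. The four functions theorem [KR, Theorem 2.1] states that, for nonnegative functions on $\mathbb R^N$, the inequality $f_1(x)f_2(x')\le f_3(x\vee x')f_4(x\wedge x')$ implies $\int f_1\int f_2\le\int f_3\int f_4$. It gives
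$$Z(\mathbf h)Z(\mathbf h')\le Z(\mathbf h\vee\mathbf h')\,Z(\mathbf h\wedge\mathbf h').$$
In Murota's terminology [Mu], $\log Z$ is L-concave.

Choose $\mathbf h^0$ whose vector $k$ is bounded, and put $f(\mathbf h)=\log\big(Z(\mathbf h^0+\mathbf h)/Z(\mathbf h^0)\big)$. Normalize $\min_jh_j=0$. By (13) there is a fixed integer $l$ such that, for large $s$ and $N$, we have $f\le-1$ when $\max h_j=l$ and $f\le C$ when $\max h_j<l$.

The lattice inequality, applied to $\mathbf h$ and the constant vector $l$, gives
$$f(\mathbf h)\le f(\mathbf h\wedge l)+f((\mathbf h-l)_+).$$
By induction, $f(\mathbf h)\le C-\lfloor\max_jh_j/l\rfloor$. So the terms with $|k|>\log^2s$ have relative weight $O(1/s)$.

### Summation

Poisson summation gives
$$\gamma^{\frac{m-1}2}\sum_{n\in\mathbb Z^{m-1}}e^{-\gamma\langle n-x,\mathsf C^{-1}(n-x)\rangle}=\det(\pi\mathsf C)^{1/2}\,\theta_\beta(x).$$
This is bounded below uniformly in real $x$. So the errors in (13) sum to a relative error $O(\log s/s)$.

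Define $\mathsf A_\Sigma$ like $\mathsf A$, with the first $m-1$ gaps in place of the bands. The forms $2\partial_z\omega_l\,dz$ are a basis of the holomorphic differentials on $y^2=R(z)$. Their integrals over these gaps form a unimodular matrix, and their integrals over the bands form $i\pi\mathsf C$. Hence $\det(\pi\mathsf C)=\mathsf A/\mathsf A_\Sigma$, and $\theta_2$ is the Riemann theta function of this curve, with $a$-cycles around the gaps. Thomae's formula [Fa] states that
$$\theta_2(0)^2=\mathsf A_\Sigma\,(\Delta_a\Delta_b)^{1/2}.$$
So $\sum_n\mathsf p_n$ satisfies the formula of Theorem 2 for all $N\ge N_0(s)$.

The error bound is locally uniform in $\Sigma$, and for fixed $s$ the main term is continuous in $\Sigma$. Apply the portmanteau theorem to $\Sigma$ and to slightly smaller closed gaps. This transfers the formula to the limiting process. ∎

## 7. Proof of Theorem 3

The circular Jacobi ensemble is the circular ensemble tilted by $e^{\sum f(x_i)}$, where
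$$f(x)=2\operatorname{Re}\big(\delta\log(1-e^{-2i\epsilon x})\big),\qquad f'=2\alpha\mathfrak c+2\lambda\epsilon.$$
When $\Sigma$ is empty of particles,
$$\sum_if(x_i)=-2\operatorname{Re}\Big(\delta\int_0^{i\infty}(W+is)\,dz\Big).\tag{14}$$
We compute the mean of $W$ in the tilted constrained gas, for $|k|\le\log^2s$.

**The mean on $K$.** Mark $p_0=0$ with charge zero. By (1), the tilt adds to $T$ the term
$$f'W+2s(\alpha\epsilon-\lambda\mathfrak c).$$
On $\partial K$, this term and its derivatives along bounded fields are $O(X)$. So the proof of the moment bound in Proposition 6 is unchanged, and $\mathbb E\|T-T_*\|^2\le Cs^2$.

Define $u_\delta\in\mathcal H$, which is real-linear in $\delta$, by
$$2\gamma W_*u_\delta=-(1-\Pi)\big[f'W_*+2s(\alpha\epsilon-\lambda\mathfrak c)\big].\tag{15}$$
The equation $\mathbb E\mathcal N=0$ becomes
$$2\gamma W_*(\mathbb Eu-u_0-u_\delta)=-(1-\Pi)\,\mathbb E\big[\gamma u^2+(\gamma-1)u'+f'u\big].\tag{16}$$
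So $\mathbb Eu=u_0+u_\delta+O(1/s)$ on $K$. Equation (16) extends analytically to $\mathbb H$.

**The mean far from $K$.** Let $\frac12\le y=\operatorname{Im}z\le2/\epsilon$, and put $X_z=s+|W(z)|$. For real $x$ and $r\in\mathcal R$,
$$|\mathfrak c(z-x)|\le\frac Cy,\qquad\sum_i|\mathfrak c'(z-x_i)|\le\frac{X_z}y,\qquad|r(z)|\le\frac{C\|r\|}{|\mathfrak s(z)|^2}\le\frac{C\|r\|}{y^2}.$$
Hence $\tilde\xi_z=O(1/y)$ on $E$. Then (4) with $G=\overline{\mathcal N(z)}$ gives $\mathbb E|\mathcal N(z)|^2\le Cy^{-2}\,\mathbb EX_z^2$.

Both $W$ and $W_*$ have negative imaginary part, and $|\operatorname{Im}W_*|\asymp|W_*|\asymp s$. So $|W+W_*|\ge cX_z$, and therefore
$$X_z|u(z)|\le C\big(|\mathcal N(z)|+X_z/y+\|T-T_*\|/y^2\big).$$
Squaring and taking expectations gives $s^2y^2\,\mathbb E|u(z)|^2\le C(s^2+\mathbb E|u(z)|^2)$. Thus $\mathbb E|u(z)|^2\le C/y^2$ for large $s$.

By Cauchy's formula and (16),
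$$\mathbb Eu-u_0-u_\delta=O\big(1/(sy^2)\big)\qquad(1\le y\le1/\epsilon).$$
The left side is periodic and vanishes at $i\infty$. By the Schwarz lemma it is $O(\epsilon^2e^{-2\epsilon y}/s)$ for $y\ge1/\epsilon$. So its integral over $[0,i\infty)$ is $O(1/s)$.

**Integrating the tilt.** Apply this with $t\delta$ in place of $\delta$, and integrate over $t\in[0,1]$. By (14), the tilt increases $\log Z$ by
$$-2\operatorname{Re}\Big(\delta\int_0^{i\infty}\big(W_*+is+u_0+\tfrac12u_\delta\big)dz\Big)+O(1/s).$$

For $y\ge1$ and fixed $s$, equations (2), (7) and (15) show that the functions
$$W_*+is,\qquad u_0,\qquad \gamma u_\delta+\bar\delta(\mathfrak c+i\epsilon)$$
are all $O(|\mathfrak s(z)|^{-2})$. So we may let $\epsilon\to0$ by dominated convergence.

At $\epsilon=0$ we have $\gamma u_\delta=\chi-\alpha/z$, because this function lies in $\mathcal H$ and $W_*\chi-s\lambda/z\in\mathcal R$. Since $\int_{iy}^{i\infty}(\mathfrak c+i\epsilon)\,dz=-\log(1-e^{-2\epsilon y})$, we get
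$$-\gamma\int_0^{i\infty}u_\delta\,dz=J-\bar\delta\log(2\epsilon)+o(1).$$

Marking the point $0$ does not change $u_0=\kappa(\psi-L)$. So by §6, at $\epsilon=0$,
$$W_*+is+u_0=2\partial_z\Big(s(\mathcal M-\operatorname{Im}z)-\kappa H-\big\langle\mathsf C^{-1}(k+\kappa d),\omega\big\rangle\Big)+O\Big(\frac{|k|}{s(1+y^2)}\Big)$$
on the imaginary axis.

By Morris's integral [FW], the tilt multiplies $Z^\circ$ by the product in the definition of $M_\delta$. That product is asymptotic to $M_\delta N^{|\delta|^2/\gamma}$. Since $\epsilon N=s$, formula (13) is multiplied by
$$\frac{(2s)^{-|\delta|^2/\gamma}}{M_\delta}\exp\Big(s\,\mathsf L(\mathcal M-\operatorname{Im}z)-\kappa\mathsf L(H)+\frac{\operatorname{Re}(\delta J)}\gamma-\big\langle\mathsf v,\mathsf C^{-1}(k+\kappa d)\big\rangle\Big),$$
with the same error term.

One-body weights do not affect the lattice inequality of §6. Completing the square and summing over $n$ as before proves Theorem 3. ∎

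## References

* [BEMN] G. Borot, B. Eynard, S. Majumdar, C. Nadal, Large deviations of the maximal eigenvalue of random matrices, *J. Stat. Mech.* (2011).
* [BG] G. Borot, A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, *Forum Math. Sigma* 12 (2024).
* [BMP] P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for β-ensembles, *Comm. Math. Phys.* 390 (2022).
* [Ch] L. Chekhov, Logarithmic potential β-ensembles and Feynman graphs, *Proc. Steklov Inst. Math.* 272 (2011).
* [CJV] K. Courteaut, K. Johansson, F. Viklund, Planar Coulomb gas on a Jordan arc at any temperature, arXiv:2504.19887.
* [DIKZ] P. Deift, A. Its, I. Krasovsky, X. Zhou, The Widom–Dyson constant for the gap probability in random matrix theory, *J. Comput. Appl. Math.* 202 (2007).
* [DIZ] P. Deift, A. Its, X. Zhou, A Riemann–Hilbert approach to asymptotic problems arising in the theory of random matrix models, and also in the theory of integrable statistical mechanics, *Ann. of Math.* 146 (1997).
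* [DKV] P. Deift, I. Krasovsky, J. Vasilevska, Asymptotics for a determinant with a confluent hypergeometric kernel, *IMRN* (2011).
* [Dy] F. Dyson, Fredholm determinants and inverse scattering problems, *Comm. Math. Phys.* 47 (1976).
* [Eh] T. Ehrhardt, *Comm. Math. Phys.* 262 (2006), for β = 2, and 272 (2007), for β = 1, 4.
* [Fa] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352 (1973).
* [FK] B. Fahs, I. Krasovsky, Sine-kernel determinant on two large intervals, *Comm. Pure Appl. Math.* 77 (2024).
* [Fo] P. Forrester, Asymptotics of spacing distributions 50 years later, *MSRI Publ.* 65 (2014); arXiv:1204.3225.
* [FW] P. Forrester, S. O. Warnaar, The importance of the Selberg integral, *Bull. Amer. Math. Soc.* 45 (2008).
* [KK] A. Kokotov, D. Korotkin, Tau-functions on Hurwitz spaces, *Math. Phys. Anal. Geom.* 7 (2004).
* [KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).
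* [Kr] I. Krasovsky, Gap probability in the spectrum of random matrices and asymptotics of polynomials orthogonal on an arc of the unit circle, *IMRN* (2004).
* [KS] R. Killip, M. Stoiciu, Eigenvalue statistics for CMV matrices, *Duke Math. J.* 146 (2009).
* [LV] Y. Li, B. Valkó, Operator level limit of the circular Jacobi β-ensemble, *Random Matrices Theory Appl.* 11 (2022); arXiv:2108.11039.
* [Mu] K. Murota, *Discrete Convex Analysis*, SIAM (2003).
* [VV] B. Valkó, B. Virág, Large gaps between random eigenvalues, *Ann. Probab.* 38 (2010).
* [Wi] H. Widom, Asymptotics for the Fredholm determinant of the sine kernel on a union of intervals, *Comm. Math. Phys.* 171 (1995).
* [XZZ] T. Xu, L. Zhang, Z. Zhao, Confluent hypergeometric kernel determinant on multiple large intervals, arXiv:2508.10463.
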